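\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\sS}{\mathsf S}
\newcommand{\SB}{S_{\mathrm B}}
\newcommand{\fc}{\mathfrak c}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\OO}{\mathrm O}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
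\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[A Dirichlet form method for random band matrices]{A Dirichlet Form Method for Random Band Matrices with General Variance Profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Fan, Yang and Yin on the delocalization of bulk eigenvectors of Gaussian random band matrices with general variance profiles and possibly weak interactions. We also recover their entrywise and averaged local laws, in the full range of parameters. The proof treats the squared resolvent entries as the jump rates of a random walk on the blocks. Along the matrix flow, the Dirichlet form of this walk satisfies a closed Riccati inequality, and Nash's argument for heat kernels turns the resulting lower bound into the local law. No loop hierarchy, primitive loops or spatial decay estimates are needed. The geometry enters only through the diagonal of one random walk Green's function, so the same proof applies in every dimension and without parity symmetry.
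\end{abstract}

\maketitle

\section{Introduction}

Anderson's tight-binding model \cite{Anderson} raised the question of when the eigenvectors of a disordered Hamiltonian spread over the whole system. Random band matrices (RBM), and the closely related Wegner orbital models \cite{Wegner}, pose this question in a form accessible to random matrix theory. They are Hermitian matrices indexed by a $d$-dimensional torus of side length $L$, with independent entries that are negligible beyond a distance $W$. In the bulk of the spectrum, the predicted localization length is of order $W^2$ for $d=1$, exponentially large in $W^2$ for $d=2$, and infinite for $d\ge3$ and large $W$ \cite{AALR,FM}.

Much of this picture is now rigorous. Following the flow approach of Dubova and Yang \cite{DY}, Yau and Yin \cite{YY} proved delocalization for $d=1$ and $W\ge L^{1/2+\e}$, and Drogin \cite{Drogin} proved localization for $W^2\ll L$. The method of \cite{YY} compares traces of products of arbitrarily many resolvents, which satisfy the \emph{loop hierarchy}, with deterministic \emph{primitive loops}. It was extended to $d=2$ in \cite{Band2D}, to $d\ge3$ in \cite{Band3D}, to weakly coupled blocks in \cite{TYY}, and to general one-dimensional profiles and entry distributions in \cite{ER}. Fan, Yang and Yin \cite{FYY} treated almost arbitrary profiles in dimensions one and two, including weak interactions, by reducing them to the hierarchy of a block model. The hierarchy also underlies the recent works \cite{PRBM,Yin}. For the standard two-dimensional block profile, Lai and Yang \cite{LY} closed the flow using loops of length at most two and reached polylogarithmic band widths.

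The purpose of this paper is to prove the delocalization theorem of \cite{FYY}, and the local laws behind it, by a direct argument. We use no result from the band matrix literature. Apart from It\^o calculus, the outside inputs are the general probabilistic inequalities listed in Section~\ref{sec:tools}.

\subsection{The model}
Most of the proof does not involve the lattice, so we separate the assumptions into two groups.

\begin{definition}[Gaussian matrix with a core]\label{def:core}
Let a set of $N$ indices be partitioned into blocks $[a]$, $a\in\B$, each of size $w$. Put $(\SB)_{xy}=w^{-1}$ if $x,y$ lie in the same block, and $(\SB)_{xy}=0$ otherwise. Let $S$ be a symmetric doubly stochastic matrix such that, for constants $\e_S\in(0,1]$ and $C_S>0$,
\begin{equation}\label{eq:core}
\e_S(\SB)_{xy}\le S_{xy}\le C_Sw^{-1}\qquad\text{for all }x,y.
\end{equation}
Let $H$ be Hermitian, with entries independent up to symmetry, $H_{xx}\sim\mathcal N_\R(0,S_{xx})$, and $H_{xy}\sim\mathcal N_\C(0,S_{xy})$ for $x\neq y$. For $\eta>0$, define
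\begin{equation}\label{eq:Phi}
\sS_{ab}:=\frac1w\sum_{x\in[a],\,y\in[b]}S_{xy},\qquad
\Gamma(\eta):=(1+\eta-\sS)^{-1},\qquad
\Phi(\eta):=\frac1w\max_a\Gamma(\eta)_{aa}.
\end{equation}
\end{definition}

Thus $\sS$ is the transition matrix of a symmetric random walk on $\B$, and $\Gamma$ is its Green's function.

\begin{definition}[Random band matrix]\label{def:band}
Fix $d\ge1$. In Definition~\ref{def:core}, take the index set $\Z_L^d$ with $L=nW$, divided into cubes of side $W$, so that $N=L^d$, $w=W^d$ and $\B=\Z_n^d$. Assume that $\sS_{ab}$ depends only on $b-a$, and define the interaction strength $\lambda\ge0$ by $\lambda^2:=1-\sS_{00}$. Assume that, for constants $\e_{\rm inter},c_{\rm irre}>0$,
\begin{equation}\label{eq:band}
\lambda^2\ge W^{-d+\e_{\rm inter}},\qquad
\sum_a\sS_{0a}\bigl(1-\cos(\mathbf p\cdot a)\bigr)\ge c_{\rm irre}\lambda^2|\mathbf p|^2
\quad\text{for }\mathbf p\in\tfrac{2\pi}{n}\Z^d\cap(-\pi,\pi]^d.
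\end{equation}
\end{definition}

Every matrix in \cite[Definition 1.2]{FYY} satisfies these conditions. That definition also requires $d\le2$, a finite range, translation invariance of the entire blocks of $S$, and a parity symmetry. We need none of these.

\subsection{Main results}
Let $E_k$ be the eigenvalues of $H$ and $\mathbf u_k$ the corresponding unit eigenvectors. The following statement contains \cite[Theorem 1.5]{FYY}.

\begin{theorem}[Delocalization]\label{thm:deloc}
Let $H$ be as in Definition~\ref{def:band}, and fix $\kappa,\delta,\tau,D>0$. If $W\ge L^\delta$ and $L$ is large enough, then
\[
\P\Bigl(\max_{k:|E_k|\le2-\kappa}\|\mathbf u_k\|_\infty^2\le W^\tau\eta_*\Bigr)\ge1-L^{-D},
\qquad \eta_*:=\frac{\mathbf 1_{d=1}}{(W\lambda)^2}+\frac1N .
\]
\end{theorem}

For $z=E+\ii\eta$ with $\eta>0$, let $G(z):=(H-z)^{-1}$, and let $m(z)$ be the root of $1+zm+m^2=0$ with positive imaginary part. We measure the entrywise and averaged errors together by
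\[
\Delta(z):=\|G(z)-m(z)\|_{\max}^2+\max_a\Bigl|\frac1w\sum_{x\in[a]}G_{xx}(z)-m(z)\Bigr|.
\]
The next statement contains \cite[Theorem 1.6]{FYY}.

\begin{theorem}[Local law]\label{thm:local}
In the setting of Theorem~\ref{thm:deloc}, let $d\in\{1,2\}$ and fix $\fc>0$. With probability at least $1-L^{-D}$, simultaneously for $|E|\le2-\kappa$ and $W^\fc\eta_*\le\eta\le\fc^{-1}$,
\[
\Delta(z)\le\frac{W^\tau}{W^d\ell(\eta)^d\eta},\qquad \ell(\eta):=\min\bigl(\lambda\eta^{-1/2}+1,\,n\bigr).
\]
\end{theorem}

Both theorems follow from a local law that makes no geometric assumption.

\begin{theorem}[Local law for arbitrary block geometry]\label{thm:general}
Let $H$ be as in Definition~\ref{def:core}, and fix $\kappa,\fc,\tau,D>0$. For large $N$, with probability at least $1-N^{-D}$, we have $\Delta(z)\le N^\tau\Phi(\eta)$ for all $z$ in
\[
\mathbf D:=\bigl\{E+\ii\eta:\ |E|\le2-\kappa,\ 0<\eta\le\fc^{-1},\ \Phi(\eta)\le N^{-\fc}\bigr\}.
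\]
\end{theorem}

The paper \cite{FYY} also establishes quantum diffusion asymptotics and quantum unique ergodicity. We neither use nor reprove those results.

\subsection{Key ideas}
As in \cite{FYY}, we generate a block diagonal part of $H$ by a matrix Brownian motion. The spectral parameter moves along a characteristic, as in \cite{vSW,DY,YY}, and its imaginary part is proportional to a number $s$ that decreases at unit speed. Let $P_{ab}$ be $w^{-1}$ times the sum of $|G_{xy}|^2$ over $x\in[a]$, $y\in[b]$. To leading order, $\partial_tP=P^2$. Since $P$ has row sums close to $1/s$, an error made at scale $s$ can grow by a factor $(s/s')^2$ by scale $s'$. The loop hierarchy method overcomes this instability through sharp bounds on longer loops, spatial decay and sum-zero cancellations. We replace these by three observations.

First, consider the Dirichlet form of the walk with jump rates $P$,
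\[
\ip f{\cD f}=\frac12\sum_{a,b}P_{ab}(f_a-f_b)^2=\frac1{2w}\|[f,G]\|_{\HS}^2 .
\]
It vanishes on constants, which are the most unstable direction. Because it is the squared norm of a commutator, the errors in its evolution are bounded by small multiples of $\cD/s$. Such relative errors are harmless, since $\int\dd t/s$ is only logarithmic.

Second, we need only a lower bound on $\cD$, and for this purpose the antisymmetric part of $P$ has a favorable sign. This is a discrete form of the familiar fact that an incompressible drift enhances diffusion (see, e.g., \cite{FP}). Discarding it leaves the closed inequality $\partial_t\cD\ge2\cD/s-\cD^2$, up to relative errors. This inequality is linear in the inverse of $\cD$, and it propagates a crude initial bound to all scales.

Third, the block masses $v$ of a column of $G$ satisfy $\partial_tv=Pv$ up to errors, and Ward's identity gives $\|v\|_1$. This is the setting of Nash's argument \cite{Nash}: a lower bound on the Dirichlet form and an $\ell^1$ bound yield an $\ell^2$ bound. The $\ell^2$ norms of these vectors are exactly what controls the quadratic variation of the entries of $G$.

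The closest earlier simplification that we know of is \cite{LY}. The ideas of closing the flow at two resolvents, of using operator norms of resolvent blocks, and of keeping only upper bounds on $P$ all appear there. So does an auxiliary observable whose exact algebraic identity removes error terms. That proof includes a Schatten norm bootstrap, light-weight expansions, an estimate on the difference between $P$ and its deterministic approximation, and a spatial profile for $P$. It treats one profile in $d=2$, at band widths far smaller than ours. In the polynomial regime considered here, none of those four steps is needed, and the trivial entrywise bound on the norm of a block suffices. Fourth moments of resolvent columns, of which $\|v\|_2^2$ is a block version, are also used to control fluctuations in \cite{BDH}.

\subsection*{Organization of the remaining text}
Section~\ref{sec:prelim} sets up the flow and the Dirichlet form. Section~\ref{sec:det} contains two deterministic estimates. Section~\ref{sec:global} proves the initial bounds and an averaging lemma. The three observations above are carried out in Section~\ref{sec:flow}, where the main theorems are proved.

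\subsection*{Notations}
Constants may depend on the fixed parameters in the statements, and $N$ is always large. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Inequalities between symmetric matrices are in the sense of quadratic forms. For matrices, $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\max}$ are the operator, Hilbert--Schmidt and maximum entry norms. For vectors, $\|\cdot\|$ is the Euclidean norm, and $e_x$ is a coordinate vector. The projection onto block $[a]$ is $I_a$. A vector $f\in\C^\B$ is identified with the diagonal matrix $\sum_af_aI_a$ whenever it acts on $\C^N$. An event holds with high probability (w.h.p.) if its complement has probability $\OO(N^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\le N^\e Y$ w.h.p.\ for every $\e>0$. All such bounds are uniform in the indices and in $z$.

\section{Preliminaries}\label{sec:prelim}

We work under Definition~\ref{def:core}. The spectrum of $\sS$ lies in $[-1,1]$, and $\sS$ fixes the constant vector. Hence $\Phi(\eta)$ is decreasing, $\eta\Phi(\eta)$ is nondecreasing, and
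\[
\Phi(\eta)\ge\frac1{N\eta},\qquad \Phi(\eta)\ge\frac1{w(2+\eta)}.
\]
Fix $z\in\mathbf D$, and abbreviate $m=m(z)$, $\Gamma=\Gamma(\eta)$ and $\Phi=\Phi(\eta)$. Then
\begin{equation}\label{eq:basic}
|m|\le1,\qquad \im m\asymp1,\qquad \eta\ge N^{-1},\qquad w^{-1}\lesssim\Phi\le N^{-\fc}.
\end{equation}

\subsection{Flow}
Put $T:=\e_S/2$. For $0\le t\le T$, define
\[
S_t:=S-(T-t)\SB,\qquad z_t:=z+(T-t)m,\qquad \eta_t:=\im z_t,\qquad s_t:=\eta_t/\im m .
\]
The entries of $S_t$ are at least those of $T\SB$, and its row sums equal $\sigma_t:=1-T+t$. We have
\begin{equation}\label{eq:char}
1+z_tm+\sigma_tm^2=0,\qquad \partial_ts_t=-1,\qquad s_0\asymp1,\qquad s_T\asymp\eta,\qquad \int_0^T\frac{\dd t}{s_t}\lesssim\log N .
\end{equation}
Let $H_0$ be a Gaussian Hermitian matrix with profile $S_0$. Choose $V_k$ so that the matrices $\sqrt w\,V_k$ form an orthonormal basis of the real space of block diagonal Hermitian matrices. For every complex matrix $Z$,
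\begin{equation}\label{eq:cov}
\sum_kV_kZV_k=\frac1w\sum_c\tr(I_cZ)\,I_c,\qquad
\sum_k|\tr(V_kZ)|^2=\frac1w\sum_c\|I_cZI_c\|_{\HS}^2 .
\end{equation}
Let $\beta_k$ be independent standard real Brownian motions, independent of $H_0$, and set $H_t:=H_0+\sum_k\beta_k(t)V_k$. Then $H_t$ has profile $S_t$, so $H_T$ has the law of $H$. Define
\[
G_t:=(H_t-z_t)^{-1},\qquad \Lambda_t:=\|G_t-m\|_{\max},\qquad g_{t,a}:=w^{-1}\tr(I_aG_t)-m .
\]
We usually omit the subscript $t$. It\^o's formula, \eqref{eq:cov} and $\partial_tz_t=-m$ give
\begin{equation}\label{eq:SDE}
\dd G=-\sum_kGV_kG\,\dd\beta_k+GgG\,\dd t .
\end{equation}
We also have Ward's identity $GG^*=G^*G=\eta_t^{-1}\im G$, where $\im G=(G-G^*)/2\ii$.

\subsection{Two-loops and their Dirichlet form}
Define
\[
P_{ab}:=w^{-1}\|I_aGI_b\|_{\HS}^2,\qquad \rho_a:=\eta_t^{-1}\im(m+g_a),\qquad
\cD:=\diag(\rho)-\tfrac12(P+P^\top).
\]
By Ward's identity, both the $a$-th row and the $a$-th column of $P$ sum to $\rho_a$. Therefore, for $f,h\in\R^\B$,
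\begin{equation}\label{eq:form}
\ip h{\cD f}=\frac12\sum_{a,b}P_{ab}(f_a-f_b)(h_a-h_b)=\frac1{2w}\tr\bigl([f,G]^*[h,G]\bigr).
\end{equation}
In particular, $\cD\ge0$.

\subsection{Propagators}
We add a small mass $\mu$ to $\cD$ and compare the result with the inverse of a deterministic matrix $R$. Set
\begin{equation}\label{eq:R}
\Theta:=(\log N)^5\,\Gamma,\qquad R_t:=s_t+s_t^2\Theta,\qquad \mu_t:=\frac{s_T}{10s_t^2},\qquad
Y_t:=R_t^{1/2}(\cD_t+\mu_t)R_t^{1/2}.
\end{equation}
The matrix $\Theta$ is positive definite and independent of $t$. The matrices $R_t$ commute with each other, and
\begin{equation}\label{eq:Rflow}
\partial_tR=1-\frac2sR,\qquad \partial_t\mu=\frac2s\mu,\qquad \mu\le\frac1{10s},\qquad
\|\Theta\|_{\max}=w\Phi(\log N)^5 .
\end{equation}

\subsection{Probabilistic inequalities}\label{sec:tools}
Below, $\xi$ is a standard Gaussian vector in $\R^k$, $q\ge2$, and $C_q$ depends only on $q$.

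\begin{enumerate}
\item[(P1)] \emph{Gaussian concentration} \cite[Theorem 5.6]{BLM}. If $F$ is $K$-Lipschitz, then $\|F(\xi)-\E F(\xi)\|_{L^q}\le C_qK$.

\item[(P2)] \emph{Meyer's inequality} \cite[Proposition 1.5.4]{Nualart}. For a bounded Lipschitz map $U:\R^k\to\C^k$, put $\delta(U):=\sum_i(\xi_iU_i-\partial_iU_i)$. Then
$\E|\delta(U)|^q\le C_q\,\E\bigl(\|U\|^q+\|\nabla U\|_{\HS}^q\bigr)$.

\item[(P3)] \emph{Matrix tail bounds} \cite[Theorems 1.1 and 1.2]{Tropp}. Consider Hermitian matrices of dimension at most $N$. If the $X_i$ are deterministic and $\sum_iX_i^2\le1$, then $\P(\|\sum_i\xi_iX_i\|\ge r)\le2Ne^{-r^2/2}$. If the $Z_i$ are independent, $0\le Z_i\le K$ and $\sum_i\E Z_i=1$, then $\sum_iZ_i\ge1/2$ with probability at least $1-Ne^{-1/(8K)}$.

\item[(P4)] \emph{The exponential martingale inequality} \cite[Chapter IV, \S3]{RY}. If $M$ is a continuous real local martingale with $M_0=0$, then $\P(\sup_{t\le T}|M_t|\ge r,\ [M]_T\le K)\le2e^{-r^2/(2K)}$.
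\end{enumerate}

\section{Deterministic analysis}\label{sec:det}

The first lemma is the only place where the lattice is used.

\begin{lemma}[Green's function of the block walk]\label{lem:Phi}
Under Definition~\ref{def:band}, for all $\eta>0$,
\begin{equation}\label{eq:Phibound}
\Phi(\eta)\lesssim\frac1{N\eta}+\frac{\mathbf 1_{d=1}}{W\lambda\sqrt\eta}+\frac{\mathbf 1_{d\ge2}\log N}{W^d\lambda^2}.
\end{equation}
If $d\in\{1,2\}$, then also $\Phi(\eta)\lesssim(\log N)/(W^d\ell(\eta)^d\eta)$.
\end{lemma}

\begin{proof}
The Fourier transform on $\Z_n^d$ and \eqref{eq:band} give
\[
\Gamma(\eta)_{aa}\lesssim\frac1{n^d}\sum_{k\in\Z^d,\ \|k\|_\infty\le n/2}\frac1{\eta+\lambda^2|k|^2/n^2}.
\]
The term $k=0$ contributes $1/(n^d\eta)$. For $d=1$, the other terms contribute at most $2\int_0^\infty(\eta+\lambda^2x^2)^{-1}\dd x=\pi/(\lambda\sqrt\eta)$. For $d\ge2$, they contribute $\OO(\lambda^{-2}n^{2-d}\sum_{j=1}^nj^{d-3})=\OO(\lambda^{-2}\log N)$. This proves \eqref{eq:Phibound}.

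If $\eta\le\lambda^2$, then $\ell(\eta)\le\min(2\lambda\eta^{-1/2},n)$, and the last assertion follows from \eqref{eq:Phibound}. If $\eta>\lambda^2$, then $\ell(\eta)\le2$, and it follows from $\Gamma(\eta)\le\eta^{-1}$.
\end{proof}

\begin{lemma}[Stability]\label{lem:stab}
Uniformly in $t\in[0,T]$, the matrix $(1-m^2S_t)^{-1}$ has norm $\OO(1)$ on $\ell^\infty$ and on $\ell^1$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $\ell^\infty$. Since $\SB^2=\SB$,
\[
Q:=(1-Tm^2\SB)^{-1}=1+\frac{Tm^2}{1-Tm^2}\SB .
\]
Moreover, $|1-Tm^2|\ge1-T\re m^2\ge1-T+2T(\im m)^2$. The matrix $S':=S_t-T\SB$ has nonnegative entries and row sums at most $1-T$. Hence
\[
\|m^2QS'\|_{\infty\to\infty}\le1-T+\frac{T(1-T)}{1-T+2T(\im m)^2},
\]
which is bounded away from $1$. Now expand $(1-m^2S_t)^{-1}=(1-m^2QS')^{-1}Q$ in a geometric series.
\end{proof}

\section{Global laws and averaging}\label{sec:global}

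We need two estimates at fixed times. The first starts the flow.

\begin{lemma}[Global laws]\label{lem:global}
We have $\Lambda_0\prec w^{-1/2}$, and $Y_0\ge1$ w.h.p.
\end{lemma}

The second is a form of the well-known fluctuation averaging bound \cite{EKYY,HKR}. We include a proof because we need a version with a cutoff.

\begin{lemma}[Averaging]\label{lem:FA}
Let $t\in[0,T]$ and $\Psi\in[w^{-1/2},1]$ be deterministic. For every fixed $q\ge2$ and every block $a$,
\[
\bigl\|\mathbf 1(\Lambda_t\le\Psi)\,g_{t,a}\bigr\|_{L^q}\lesssim\Psi^2 .
\]
\end{lemma}

Both proofs use the residual of the self-consistent equation, as in \cite{HKR}. Put
\[
\gamma_x:=G_{xx}-m,\qquad \Pi_x:=(H_tG)_{xx}+\sum_y(S_t)_{xy}G_{yy}G_{xx}.
\]
From $H_tG=1+z_tG$ and the first identity in \eqref{eq:char}, we get
\begin{equation}\label{eq:sce}
\bigl((1-m^2S_t)\gamma\bigr)_x=m\gamma_x(S_t\gamma)_x-m\Pi_x .
\end{equation}
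Write $H_t=\sum_i\xi_iX_i$, where the $\xi_i$ are the standardized real and imaginary parts of its independent entries. The deterministic Hermitian matrices $X_i$ satisfy
\begin{equation}\label{eq:X}
\sum_i(X_i)_{xy}\overline{(X_i)_{x'y'}}=\delta_{xx'}\delta_{yy'}(S_t)_{xy},\qquad \partial_iG=-GX_iG .
\end{equation}
It follows that $\Pi_x=\sum_i(\xi_i-\partial_i)(X_iG)_{xx}$. In particular, $\E\Pi_x=0$ by Gaussian integration by parts.

\subsection{Proof of Lemma~\ref{lem:global}}
For $0<r\le1$, put $\zeta_r:=-\sigma_0rm-(rm)^{-1}$. Then $\zeta_1=z_0$ and $\im\zeta_r\ge T\im m/r$. In this paragraph let $G=(H_0-\zeta_r)^{-1}$, so that \eqref{eq:sce} holds at $t=0$ with $rm$ in place of $m$. By \eqref{eq:X},
\[
\|\nabla G_{xy}\|^2\le C_Sw^{-1}\|G\|^4\lesssim w^{-1}.
\]
Thus (P1) gives $G_{xy}-\E G_{xy}\prec w^{-1/2}$ and $\operatorname{Var}G_{xy}\lesssim w^{-1}$. For $x\ne y$ we have $\E G_{xy}=0$, because conjugation by a diagonal matrix of signs preserves the law of $H_0$. Take expectations in \eqref{eq:sce}. As $S_0$ has row sums $1-T$, we obtain
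\[
T\|\E\gamma\|_\infty\le\|\E\gamma\|_\infty^2+Cw^{-1}.
\]
The quantity $\|\E\gamma\|_\infty$ is continuous in $r$ and tends to $0$ as $r\to0$. It can never equal $T/2$, so it is $\OO(w^{-1})$ for all $r$. Taking $r=1$ proves the first claim.

For the second claim, (P3) gives $\|H_0-z_0\|\le2\log N$ w.h.p. Since $[f,H_0]=-(H_0-z_0)[f,G_0](H_0-z_0)$, on this event \eqref{eq:form} yields, for all $f\in\R^\B$,
\begin{equation}\label{eq:D0}
(2\log N)^4\ip f{\cD_0f}\ge\frac1{2w}\|[f,H_0]\|_{\HS}^2\ge\ip f{\cE f},\qquad
\cE:=\frac1w\sum_{\{x,y\}}\chi_{xy}S_{xy}\,d_{xy}d_{xy}^\top .
\end{equation}
The sum runs over unordered pairs in different blocks with $S_{xy}>0$. Here $d_{xy}:=e_a-e_b$ for $x\in[a]$, $y\in[b]$, and $\chi_{xy}:=\mathbf 1(|(H_0)_{xy}|^2\ge S_{xy})$. On these pairs $S_0=S$, so the $\chi_{xy}$ are independent with mean $1/e$. Therefore $e\,\E\cE=1-\sS$, and the matrix
\[
\Gamma^{1/2}(e\,\cE+\eta)\Gamma^{1/2}
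\]
has expectation $1$. Since $\|\Gamma^{1/2}d_{xy}\|^2\le4w\Phi$, each of its random summands has norm $\OO(\Phi/w)=\OO(N^{-\fc})$. Split the deterministic summand $\eta\Gamma$ into equal pieces that are as small. Then (P3) gives $e\,\cE+\eta\ge\Gamma^{-1}/2$ w.h.p. By \eqref{eq:D0} and $\mu_0\asymp\eta$,
\[
\cD_0+\mu_0\gtrsim(\log N)^{-4}\Gamma^{-1}.
\]
On the other hand, $R_0^{-1}\le s_0^{-2}\Theta^{-1}\lesssim(\log N)^{-5}\Gamma^{-1}$. Hence $Y_0\ge1$ w.h.p. \qed

\subsection{Proof of Lemma~\ref{lem:FA}}
We claim that every deterministic $\omega\in\C^N$ satisfies
\begin{equation}\label{eq:FAclaim}
\Bigl\|\mathbf 1(\Lambda\le\Psi)\sum_x\omega_x\Pi_x\Bigr\|_{L^q}\lesssim\bigl(w\|\omega\|_\infty+\|\omega\|_1\bigr)\Psi^2 .
\end{equation}
To deduce the lemma, take $\omega=w^{-1}(1-m^2S_t)^{-1}\mathbf 1_{[a]}$. Lemma~\ref{lem:stab} gives $w\|\omega\|_\infty+\|\omega\|_1\lesssim1$, and \eqref{eq:sce} gives $g_a=-m\sum_x\omega_x\Pi_x+\OO(\Lambda^2)$.

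To prove \eqref{eq:FAclaim}, order the indices by decreasing $|\omega_x|$ and cut them into consecutive groups of size $w$. The maximum of $|\omega_x|$ on a group is at most its average on the preceding group. These maxima therefore sum to at most $\|\omega\|_\infty+\|\omega\|_1/w$. By the triangle inequality and scaling, we may assume that $\omega$ is supported on a set $J$ of size $w$ and that $\|\omega\|_\infty=1/w$.

Condition on the entries $(H_t)_{xy}$ with $x,y\notin J$. From now on, $i$ and $\nabla$ refer to the remaining Gaussian coordinates. Then \eqref{eq:X} holds with $S_t$ replaced by $S^J_{xy}:=(S_t)_{xy}\mathbf 1(x\in J\text{ or }y\in J)$, whose entries have total sum at most $2w$. We have
\[
\sum_x\omega_x\Pi_x=\delta(U),\qquad U_i:=\sum_x\omega_x(X_iG)_{xx}.
\]
On $\{\Lambda\le3\Psi\}$ we have $|G_{xy}|^2\lesssim\delta_{xy}+\Psi^2$. Using $w^{-1}\le\Psi^2$, we find on this set that
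\begin{gather*}
\|\nabla G_{xy}\|^2=\sum_{x',y'}S^J_{x'y'}|G_{xx'}|^2|G_{y'y}|^2\lesssim w^{-1}+\Psi^2+w\Psi^4\lesssim w\Psi^4,\\
\|U\|^2=\sum_{x,y}|\omega_x|^2S^J_{xy}|G_{yx}|^2\lesssim\frac{\Psi^2}w,\qquad
\|\nabla U\|_{\HS}^2=\sum_{x,y}|\omega_x|^2S^J_{xy}\|\nabla G_{yx}\|^2\lesssim\Psi^4 .
\end{gather*}
Let $\chi:=\min\{1,(3-\Lambda/\Psi)_+\}$. This Lipschitz function vanishes for $\Lambda\ge3\Psi$, and the first bound gives $\|\nabla\chi\|^2\lesssim w\Psi^2$ almost everywhere. Hence $\|\chi U\|+\|\nabla(\chi U)\|_{\HS}\lesssim\Psi^2$ almost everywhere, and (P2) gives $\|\delta(\chi U)\|_{L^q}\lesssim\Psi^2$, uniformly in the conditioning. On the open set $\{\Lambda<2\Psi\}$ we have $\chi=1$, so $\delta(\chi U)=\delta(U)$ there. This proves \eqref{eq:FAclaim}. \qed

\section{Analysis of the flow}\label{sec:flow}

We keep the setting of Section~\ref{sec:prelim}. The goal of this section is the following estimate.

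\begin{theorem}[Local law at the final time]\label{thm:flow}
Uniformly in $z\in\mathbf D$, we have $\Lambda_T\prec\Phi^{1/2}$.
\end{theorem}

Define
\[
\Psi:=\Phi^{1/3},\qquad t_*:=T\wedge\inf\{t:\Lambda_t\ge\Psi\}.
\]
By \eqref{eq:basic} and \eqref{eq:Rflow}, $w^{-1/2}\le\Psi\le N^{-\fc/3}$ and $\|\Theta\|_{\max}\le w\Psi$. For $t<t_*$, we have the a priori bounds
\begin{gather}
\|G\|\lesssim\frac1s,\qquad \|g\|_\infty\le\Psi,\qquad \rho_a=\frac{1+\OO(\Psi)}s,\qquad \|Ge_x\|^2=\|G^*e_x\|^2\lesssim\frac1s,\label{eq:ap1}\\
\|I_aGI_b\|\le1+w\Psi\le2w\Psi,\qquad \|I_aG\|^2=\|GI_a\|^2=\frac{\|I_a(\im G)I_a\|}{\eta_t}\lesssim\frac{w\Psi}s.\label{eq:ap2}
\end{gather}
These follow from $\Lambda\le\Psi$ and Ward's identity, and they hold equally for $G^*$. The proof of Theorem~\ref{thm:flow} has four steps.

\medskip
\noindent\textbf{Step 1} (Riccati inequality): Write $\dd\cD=\cB\,\dd t+\sum_k\cM_k\,\dd\beta_k$, with real symmetric matrices $\cB$ and $\cM_k$. For $t<t_*$,
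\begin{equation}\label{eq:step1}
\cB\ge\frac{2-C\Psi}s\,\cD-\cD^2,\qquad \sum_k\cM_kR\cM_k\le\frac{C\Psi^2}s\,\cD .
\end{equation}

\noindent\textbf{Step 2} (Nash inequality): W.h.p., for all $t<t_*$ and all $v\in\R^\B$,
\begin{equation}\label{eq:step2}
\ip v{Pv}\le\frac1{2s}\|v\|^2+w\Phi(\log N)^5\|v\|_1^2 .
\end{equation}

\noindent\textbf{Step 3} (Spreading of rows and columns): Let $\psi=Ge_y$ or $\psi=G^*e_y$, and put $v_a:=\|I_a\psi\|^2$. W.h.p., for all $y$ and all $t\le t_*$,
\begin{equation}\label{eq:step3}
\|v\|^2\le\frac{w\Phi(\log N)^7}{s}.
\end{equation}

\noindent\textbf{Step 4} (Resolvent entries): We have $\Lambda_{t_*}\prec\Phi^{1/2}$, and $t_*=T$ w.h.p.

\medskip
We first explain how the results of the introduction follow.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $z\in\mathbf D$, and recall that $G_T$ has the law of $G(z)$. For small $\e>0$, Theorem~\ref{thm:flow} gives $\Lambda_T\le N^\e\Phi^{1/2}$ w.h.p. Lemma~\ref{lem:FA} with this threshold, together with Markov's inequality, gives $\|g_T\|_\infty\prec N^{2\e}\Phi$. Thus $\Delta(z)\prec\Phi$.

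Take a union bound over an $N^{-10}$-net of $\mathbf D$. On $\mathbf D$, the functions $G$ and $m$ are bounded by $N$ and are $N^2$-Lipschitz, and $\Phi\gtrsim N^{-1}$. By the monotonicity of $\Phi$ and $\eta\Phi$, the value of $\Phi$ changes by at most a factor $2$ over distance $N^{-10}$. The bound therefore extends to all of $\mathbf D$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:deloc} and~\ref{thm:local}]
We have $W\le N\le W^{d/\delta}$. For $\eta\ge W^\fc\eta_*$, the bounds \eqref{eq:Phibound} and \eqref{eq:band} give
\[
\Phi(\eta)\lesssim W^{-\fc/2}+W^{-\e_{\rm inter}}\log N .
\]
So in every dimension Theorem~\ref{thm:general}, with a smaller constant in place of $\fc$, covers the region $|E|\le2-\kappa$, $W^\fc\eta_*\le\eta\le\fc^{-1}$. The last assertion of Lemma~\ref{lem:Phi} now gives Theorem~\ref{thm:local}.

For Theorem~\ref{thm:deloc}, we may assume $\tau<1$. Take $\eta=W^{\tau/2}\eta_*$, which is at most $1$ because $\eta_*\le2/W$. W.h.p., $|G_{xx}(E+\ii\eta)|\le2$ for all $x$ and all $|E|\le2-\kappa$. For $|E_k|\le2-\kappa$, the spectral theorem then gives
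\[
|\mathbf u_k(x)|^2\le\eta\im G_{xx}(E_k+\ii\eta)\le2\eta\le W^\tau\eta_* .\qedhere
\]
\end{proof}

\subsection{Step 1: Riccati inequality}
Fix $f\in\R^\B$ and put $K:=[f,G]$, so that $\|K\|_{\HS}^2=2w\ip f{\cD f}$. By \eqref{eq:form}, $\ip h{\cD f}$ is a linear combination of the numbers $|G_{xy}|^2$. Its derivative with respect to $G$ in a direction $Z$ is
\begin{equation}\label{eq:variation}
\frac1w\sum_{a,b}(f_a-f_b)(h_a-h_b)\sum_{x\in[a],\,y\in[b]}\re(\overline{G_{xy}}Z_{xy})
=\frac1w\re\tr\bigl(K^*[h,Z]\bigr).
\end{equation}
By \eqref{eq:cov}, the It\^o correction in $\dd P_{ab}$ is $w^{-1}\sum_k\|I_aGV_kGI_b\|_{\HS}^2\,\dd t=(P^2)_{ab}\,\dd t$. Thus \eqref{eq:SDE} gives
\begin{equation}\label{eq:drift}
\ip f{\cB f}=\frac12\sum_{a,b,c}P_{ac}P_{cb}(f_a-f_b)^2+\frac1w\re\tr\bigl(K^*[f,GgG]\bigr).
\end{equation}

\emph{The drift.} The diagonal matrices $f$ and $g$ commute, so $[f,GgG]=KgG+GgK$. The last term of \eqref{eq:drift} is therefore bounded in absolute value by
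\[
2w^{-1}\|g\|_\infty\|G\|\,\|K\|_{\HS}^2\lesssim\frac\Psi s\ip f{\cD f}.
\]
For the first term, put $\alpha_c:=\sum_aP_{ac}(f_c-f_a)$ and $\alpha'_c:=\sum_bP_{cb}(f_c-f_b)$. Then $(\alpha+\alpha')/2=\cD f$. Expanding the square of $f_a-f_b=(f_c-f_b)-(f_c-f_a)$, we see that the first term equals
\[
\frac12\sum_{a,b}(\rho_a+\rho_b)P_{ab}(f_a-f_b)^2-\ip\alpha{\alpha'}.
\]
Since $\ip\alpha{\alpha'}\le\|(\alpha+\alpha')/2\|^2$, this is at least $2(\min_a\rho_a)\ip f{\cD f}-\|\cD f\|^2$. The first bound in \eqref{eq:step1} now follows from \eqref{eq:ap1}.

\emph{The noise.} Taking $Z=-GV_kG$ in \eqref{eq:variation} gives $\ip h{\cM_kf}=w^{-1}\re\tr(V_kG[h,K^*]G)$. Apply \eqref{eq:cov}, split the commutator, and take the adjoint of its second term. This yields
\begin{equation}\label{eq:noise}
\sum_k\ip h{\cM_kf}^2\le\frac2{w^3}\sum_c\Bigl(\|I_cG\,h\,K^*GI_c\|_{\HS}^2+\|I_cG^*h\,KG^*I_c\|_{\HS}^2\Bigr).
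\end{equation}
Let $h$ range over the vectors $\sqrt s\,e_a$ and the columns of $s\Theta^{1/2}$. Then $\sum_hhh^\top=R$, so the left sides of \eqref{eq:noise} add up to $\sum_k\ip f{\cM_kR\cM_kf}$.

Consider the first term on the right, and put $X:=K^*G$. By \eqref{eq:ap2}, the vectors $\sqrt s\,e_a$ satisfy
\[
\sum_{h,c}\|I_cGhXI_c\|_{\HS}^2\le s\sum_{a,c}\|I_cGI_a\|^2\|I_aXI_c\|_{\HS}^2\lesssim sw^2\Psi^2\|X\|_{\HS}^2 .
\]
The columns of $s\Theta^{1/2}$ have $\sum_hh_a^2=s^2\Theta_{aa}\le s^2w\Psi$ for each $a$. So they satisfy
\[
\sum_{h,c}\|I_cGhXI_c\|_{\HS}^2\le s^2w\Psi\sum_c\|I_cG\|^2\|XI_c\|_{\HS}^2\lesssim sw^2\Psi^2\|X\|_{\HS}^2 .
\]
Finally, $\|X\|_{\HS}^2\lesssim s^{-2}w\ip f{\cD f}$. The second term of \eqref{eq:noise} obeys the same bounds, with $G^*$ and $KG^*$ in place of $G$ and $X$. Multiplying by $2w^{-3}$ proves the second bound in \eqref{eq:step1}.

\subsection{Step 2: Nash inequality}
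We show that the smallest eigenvalue of $Y$ stays above $9/10$. We use the trace of a negative power as a barrier, in the spirit of \cite{BSS}.

Let $A:=\cD+\mu$, so that $\cD\le A$ and $\cD^2\le A^2$. For $t<t_*$, by \eqref{eq:step1} and \eqref{eq:Rflow}, the drift of $A$ is at least $(2-C\Psi)A/s-A^2$. Also, $\partial_tR^{1/2}=(\frac12R^{-1}-s^{-1})R^{1/2}$. In the equation for $Y=R^{1/2}AR^{1/2}$, the terms $\pm2Y/s$ therefore cancel. We obtain $\dd Y=\widetilde\cB\,\dd t+\sum_k\widetilde\cM_k\,\dd\beta_k$, where $\widetilde\cM_k=R^{1/2}\cM_kR^{1/2}$ and
\begin{equation}\label{eq:Y}
\widetilde\cB\ge\frac12\bigl(R^{-1}Y+YR^{-1}\bigr)-YR^{-1}Y-\frac{C\Psi}sY,\qquad
\sum_k\widetilde\cM_k^2\le\frac{C\Psi^2}sY .
\end{equation}

Let $p:=\lceil(\log N)^2\rceil$. The first derivative of $\tr Y^{-p}$ in a symmetric direction $M$ is $-p\tr(Y^{-p-1}M)$. In an eigenbasis of $Y$, with eigenvalues $y_i>0$, the second derivative is
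\[
p\sum_{l=1}^{p+1}\sum_{i,j}y_i^{-l}y_j^{-(p+2-l)}M_{ij}^2\le p(p+1)\tr(Y^{-p-2}M^2),
\]
by the weighted arithmetic--geometric mean inequality. Let $t_1$ be the minimum of $t_*$ and the first time at which $Y$ has an eigenvalue at most $9/10$. For $t<t_1$, It\^o's formula and \eqref{eq:Y} bound the drift of $\tr Y^{-p}$ by
\[
p\tr\bigl(R^{-1}(Y^{1-p}-Y^{-p})\bigr)+\frac{Cp\Psi}s\tr Y^{-p}+\frac{Cp^2\Psi^2}s\tr Y^{-p-1}
\le\frac{pN}s+\frac{Cp^2\Psi}s\tr Y^{-p}.
\]
Here we used $y^{1-p}-y^{-p}\le1$ for $y>0$, and $\tr R^{-1}\le N/s$.

The event $\Omega_0:=\{Y_0\ge1\}$ depends only on $H_0$, and on it $\tr Y_0^{-p}\le N$. For fixed $N$, the integrands are bounded before $t_1$, so the stopped stochastic integral has mean zero on $\Omega_0$. Since $p^2\Psi\log N\to0$, Gr\"onwall's inequality and \eqref{eq:char} give
\[
\E\bigl[\mathbf 1_{\Omega_0}\tr Y_{t_1}^{-p}\bigr]\lesssim pN\log N .
\]
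By Markov's inequality, the probability that $\Omega_0$ occurs and $Y_{t_1}$ has an eigenvalue at most $9/10$ is at most $N^2(9/10)^p$. Together with Lemma~\ref{lem:global}, this shows that w.h.p.\ $Y_t\ge9/10$ for all $t\le t_*$.

On this event,
\[
\cD+\mu\ge\frac9{10}R^{-1}=\frac9{10s}(1+s\Theta)^{-1}\ge\frac9{10s}-\Theta .
\]
Using \eqref{eq:ap1} and \eqref{eq:Rflow}, we conclude that for $t<t_*$,
\[
\ip v{Pv}=\sum_a\rho_av_a^2-\ip v{\cD v}\le\frac{1/5+C\Psi}s\|v\|^2+\|\Theta\|_{\max}\|v\|_1^2 .
\]
This proves \eqref{eq:step2}.

\subsection{Step 3: Spreading of rows and columns}
We treat $\psi=Ge_y$. For $G^*e_y$, one replaces $G,g,P$ by $G^*,\bar g,P^\top$, which changes neither \eqref{eq:step2} nor the a priori bounds. By \eqref{eq:SDE} and \eqref{eq:cov},
\begin{equation}\label{eq:v}
\dd v_a=(Pv)_a\,\dd t+2\re\ip{I_a\psi}{Gg\psi}\,\dd t-2\sum_k\re\ip{G^*I_a\psi}{V_k\psi}\,\dd\beta_k .
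\end{equation}
Let $t<t_*$. Then $\|v\|_1=\|\psi\|^2\lesssim1/s$ and $\|v\|_\infty\lesssim1+w\Psi^2\lesssim w\Psi^2$. By \eqref{eq:cov}, every vector $\varphi$ satisfies
\begin{equation}\label{eq:qv}
\sum_k|\ip\varphi{V_k\psi}|^2=\frac1w\sum_c\|I_c\varphi\|^2v_c\lesssim\Psi^2\|\varphi\|^2 .
\end{equation}
Put $F:=\|v\|^2$, so that $\dd F=2\sum_av_a\,\dd v_a+\sum_a\dd[v_a]$. Write $v\psi=\sum_av_aI_a\psi$. Apart from $2\ip v{Pv}$, the drift of $F$ has two terms. By \eqref{eq:ap1}, \eqref{eq:ap2} and \eqref{eq:qv}, these two terms and the quadratic variation of $F$ satisfy
\begin{align*}
4|\ip{v\psi}{Gg\psi}|&\lesssim\|v\|_\infty\|G\|\,\|g\|_\infty\|\psi\|^2\lesssim\frac{w\Psi^3}{s^2},\\
\sum_a\frac{\dd[v_a]}{\dd t}&\lesssim\Psi^2\sum_a\|G^*I_a\|^2v_a\lesssim\frac{w\Psi^3}{s^2},\\
\frac{\dd[F]}{\dd t}&\lesssim\Psi^2\|G^*v\psi\|^2\le\Psi^2\|G\|^2\|v\|_\infty^2\|\psi\|^2\lesssim\frac{w^2\Psi^6}{s^3}.
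\end{align*}
Recall that $\Psi^3=\Phi$ and $\partial_ts=-1$. Hence, up to time $t_*$,
\[
\dd(sF)=\Bigl(2s\ip v{Pv}-F+\OO\Bigl(\frac{w\Phi}s\Bigr)\Bigr)\dd t+\dd M,
\]
where $M$ is a martingale with $M_0=0$ and $[M]_{t_*}\lesssim(w\Phi)^2\log N$.

On the event of Step 2, the drift is at most $Cw\Phi(\log N)^5/s$, so its integral is at most $Cw\Phi(\log N)^6$. By (P4), $\sup_{t\le t_*}|M_t|\le w\Phi(\log N)^2$ w.h.p. Finally, $s_0F_0\le s_0\|G_0\|^4\lesssim1\lesssim w\Phi$. Adding these bounds and taking a union over $y$ proves \eqref{eq:step3}.

\subsection{Step 4: Resolvent entries}
Integrating \eqref{eq:SDE} gives
\[
(G_{t_*}-G_0)_{xy}=-\sum_k\int_0^{t_*}\ip{G^*e_x}{V_kGe_y}\,\dd\beta_k+\int_0^{t_*}\ip{G^*e_x}{gGe_y}\,\dd t .
\]
Let $v'$ and $v$ be the vectors of block masses of $G^*e_x$ and $Ge_y$. By the identity in \eqref{eq:qv}, the stochastic integral has quadratic variation $w^{-1}\int_0^{t_*}\ip{v'}v\,\dd t$. By Cauchy--Schwarz and \eqref{eq:step3}, this is $\OO(\Phi(\log N)^8)$ w.h.p. Applying (P4) to the real and imaginary parts, we see that the stochastic integral is $\prec\Phi^{1/2}$.

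By \eqref{eq:ap1}, the second integral is bounded by a constant times
\[
\int_0^T\mathbf 1(\Lambda_t\le\Psi)\,\|g_t\|_\infty\frac{\dd t}{s_t}.
\]
Lemma~\ref{lem:FA} and Minkowski's inequality bound the $L^q$ norm of this variable by $\OO(N^{1/q}\Psi^2\log N)$, for every fixed $q$. It is therefore $\prec\Psi^2=\Phi^{2/3}$.

Combining these bounds with Lemma~\ref{lem:global} and a union bound over $x,y$, we obtain
\[
\Lambda_{t_*}\prec w^{-1/2}+\Phi^{1/2}+\Phi^{2/3}\lesssim\Phi^{1/2}\le N^{-\fc/6}\Psi .
\]
In particular, $\Lambda_{t_*}<\Psi$ w.h.p. Since $\Lambda_t$ is continuous, this forces $t_*=T$. This completes Step 4 and the proof of Theorem~\ref{thm:flow}. \qed

\end{document}
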